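\documentclass{amsart}
\usepackage{amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\po}{\partial}
\newcommand{\ve}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\wto}{\rightharpoonup}
\newcommand{\Me}{\operatorname{M}}
\newcommand{\supp}{\operatorname{supp}}
\DeclareMathOperator*{\esslim}{ess\,lim}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\numberwithin{equation}{section}

\begin{document}

\title[Strong traces for isentropic gas dynamics]
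{Strong traces for isentropic gas dynamics\\ and the decay of solutions\\ with almost periodic data}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We consider bounded entropy solutions of the one-dimensional isentropic Euler equations, for any adiabatic exponent $\gamma>1$ and with vacuum allowed. We prove that they have strong traces on both sides of every Lipschitz curve, and in particular that they are strongly continuous in time. We deduce that every such solution with Besicovitch almost periodic initial data decays to the mean value of the data.
\end{abstract}

\maketitle

\section{Introduction}\label{S:1}

This paper concerns the existence of strong traces, and the long-time behavior, of bounded entropy solutions of the equations of isentropic gas dynamics
\begin{equation}\label{e1.1}
\rho_t+m_x=0,\qquad m_t+\Big(\frac{m^2}{\rho}+\kappa\rho^\gamma\Big)_x=0 .
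\end{equation}
Here $\rho\ge0$ is the density, $m=\rho u$ is the momentum and $\gamma>1$. We write $U=(\rho,m)$ and use the customary normalization
$$
\theta=\frac{\gamma-1}2,\qquad \kappa=\frac{\theta^2}{\gamma},\qquad \lambda=\frac{3-\gamma}{2(\gamma-1)},
$$
so that $\lambda>-1/2$ and $\theta(2\lambda+1)=1$. The Riemann invariants are $z=u-\rho^\theta$ and $w=u+\rho^\theta$. We fix an arbitrary $M>0$, and all solutions take values in the compact convex set
$$
\cS:=\{(\rho,m)\,:\,\rho\ge0,\ |m|\le\rho(M-\rho^\theta)\}.
$$
It consists of the vacuum $(0,0)$ and of the states with $-M\le z<w\le M$.

Let us recall the weak entropies of \eqref{e1.1} (see \cite{LPT}). They are generated by the kernels
$$
\chi(U)(\xi)=c_\lambda\big(\rho^{2\theta}-(\xi-u)^2\big)_+^\lambda,\qquad
\psi(U)(\xi)=\big(\theta\xi+(1-\theta)u\big)\chi(U)(\xi).
$$
These vanish for $\xi\notin(z,w)$ and vanish identically at the vacuum, and $c_\lambda$ is such that $\int\chi\,d\xi=\rho$. For $g\in C(\R)$ we set
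$$
\eta_g(U)=\int_\R g\,\chi(U)\,d\xi,\qquad q_g(U)=\int_\R g\,\psi(U)\,d\xi .
$$
A measurable map $U$ from an open set $\Omega\subset\R^2$ to $\cS$ is an \emph{entropy solution} if
\begin{equation}\label{e1.2}
\mu_g:=\po_t\eta_g(U)+\po_xq_g(U)\le0\quad\text{in }\DD'(\Omega),\qquad\text{for all convex } g\in C^2(\R).
\end{equation}
The choices $g=\pm1,\pm\xi$ give \eqref{e1.1}. Global entropy solutions with large bounded data were constructed by compensated compactness in \cite{DP,DCL,LPT,LPS}. More generally, we say that $U$ has \emph{finite entropy production} in $\Omega$ if $\mu_g$ is a finite measure on $\Omega$ for every polynomial $g$.

Since $(\eta_g,q_g)$ is a divergence-measure field, its normal component has a weak trace on any Lipschitz curve \cite{CF2}. The strong trace problem asks whether $U$ itself has a trace, attained in $L^1$. This is what one needs in order to speak of the two states adjacent to a shock curve, or of the boundary values of a solution. Scalar equations are well understood in this respect. For \eqref{e1.1} the answer was known, as far as we are aware, only for $\gamma=3$ \cite{Va1,Go}, where $\psi=\xi\chi$ and the kinetic formulation is a free transport equation. We give an affirmative answer for all $\gamma>1$.

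Our approach adapts the idea underlying the work of Espitia, Frid and Marroquin \cite{EFM} on almost periodic solutions of scalar equations, which in turn builds on Panov \cite{Pv2}. One transfers the equation from the whole space to a compact space carrying a translation invariant probability measure. There the flux terms have zero mean, and the problem behaves like a periodic one. We apply this in the direction tangent to the curve. Blowing up at a typical point of the curve gives solutions in a half-plane which dissipate no entropy and whose normal entropy fluxes are constant on the boundary. These solutions form a compact set on which the tangential translations act. The set is not a group, and a Krylov--Bogolyubov measure takes the place of the Haar measure of the Bohr compact. It provides the two features of periodic solutions that we need, namely an exact identity for the mean fluxes, and recurrence.

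The $L^1$ contraction used in \cite{EFM} is not available for systems. We rely instead on the following property of the kernels. A suitable multiple $\Lambda$ of $(-\po_\xi^2)^\lambda$ satisfies
\begin{equation}\label{e1.3}
\Lambda\chi=1,\qquad \Lambda\psi=\xi\qquad\text{on }(z,w).
\end{equation}
One consequence is that the square of the $\dot H^\lambda$ norm of the normal flux kernel is a \emph{linear} function of that kernel, so that it passes to weak limits. Another is that the conserved pairs $(\chi,\psi)$ and $(1-\Lambda\chi,\xi-\Lambda\psi)$ live on complementary sets, so that one of them can be renormalized by the stream function of the other.

\subsection{Main results}

Let $v,v^\perp$ be an orthonormal basis of the $(t,x)$-plane, let $\beta:[s_1,s_2]\to\R$ be Lipschitz, let $y_0>0$, and set
\begin{equation}\label{e1.4}
\Sigma(s)=s\,v^\perp+\beta(s)\,v,\qquad \Omega=\{\Sigma(s)+yv\,:\,s_1<s<s_2,\ 0<y<y_0\}.
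\end{equation}
This describes locally either side of a Lipschitz graph, and also the boundary of a Lipschitz domain. Nothing is assumed about the position of $\Sigma$ relative to the characteristic directions.

\begin{theorem}[Strong traces]\label{T:1.1}
Let $\gamma>1$ and let $\Omega$ be as in \eqref{e1.4}. Let $U:\Omega\to\cS$ be an entropy solution of \eqref{e1.1} or, more generally, a map with finite entropy production. Then there is a measurable $U^\Sigma:(s_1,s_2)\to\cS$ such that
\begin{equation}\label{e1.5}
\esslim_{y\to0+}\int_{s_1}^{s_2}|U(\Sigma(s)+yv)-U^\Sigma(s)|\,ds=0 .
\end{equation}
Moreover, for a.e.\ $s\in(s_1,s_2)$,
\begin{equation}\label{e1.6}
\lim_{\ve\to0}\frac1{\ve^2}\iint_{\Omega\cap B_\ve(\Sigma(s))}|U-U^\Sigma(s)|\,dx\,dt=0 .
\end{equation}
\end{theorem}

\begin{theorem}[Continuity in time]\label{T:1.2}
Let $\gamma>1$. Every entropy solution $U:(0,\infty)\times\R\to\cS$ has a representative in $C([0,\infty);L^1_{\rm loc}(\R))$.
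\end{theorem}

In Theorem~\ref{T:1.2} the inequalities \eqref{e1.2} are imposed only for $t>0$. Thus initial data which are attained weakly are automatically attained strongly. This is the key to the long-time behavior of oscillatory solutions.

A bounded function $U_0$ has \emph{mean value} $\bar U$ if $U_0(T\,\cdot)\wto\bar U$ weakly-$*$ in $L^\infty(\R)$ as $T\to\infty$. We write $U_0\in\B^1(\R)$, and call $U_0$ Besicovitch almost periodic, if it can be approximated by trigonometric polynomials in the seminorm
$$
N_1(W):=\limsup_{Y\to\infty}\frac1{2Y}\int_{-Y}^Y|W(x)|\,dx .
$$
Bounded functions in $\B^1(\R)$ have a mean value.

\begin{theorem}[Decay to the mean value]\label{T:1.3}
Let $\gamma>1$ and let $U:(0,\infty)\times\R\to\cS$ be an entropy solution. Assume that $U_0=U(0,\cdot)$ has mean value $\bar U$. Then
\begin{equation}\label{e1.7}
\lim_{t\to\infty}\frac1t\int_{|x|\le Rt}|U(t,x)-\bar U|\,dx=0\qquad\text{for all }R>0.
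\end{equation}
If $U_0\in\B^1(\R)$, then also
\begin{equation}\label{e1.8}
\lim_{t\to\infty}N_1(U(t,\cdot)-\bar U)=0 .
\end{equation}
\end{theorem}

There is no condition on the size or on the frequencies of $U_0$, and $U(t,\cdot)$ is not assumed to be almost periodic for $t>0$. The last point matters because uniqueness, which is the usual way to propagate almost periodicity, is not known in this class.

\subsection{Earlier works}

For scalar conservation laws, strong initial traces were obtained by Chen and Rascle \cite{CR}, and strong traces on Lipschitz boundaries by Vasseur \cite{Va2}. See also \cite{DOW,Pv1} and, for stochastic equations, \cite{EKKM}. The reduction of the trace problem to a rigidity statement in a half-plane, which we follow in Section~\ref{S:5}, is Vasseur's blow-up method.

For \eqref{e1.1} with $\gamma=3$, continuity in time is due to Vasseur \cite{Va1} and traces on Lipschitz curves to Golding \cite{Go}. For strictly hyperbolic, genuinely nonlinear $2\times2$ systems, Ancona, Marconi and Talamini \cite{AMT} proved a Liouville theorem in the whole plane, and Talamini \cite{Tl} proved continuity in time. These two works exclude the vacuum and use all the entropies of the system, whereas \eqref{e1.2} controls only the weak ones. Strong traces are a standing hypothesis in the relative entropy theory of shocks \cite{LV,CKV}. There they are formulated with a supremum over $y$ inside the integral in \eqref{e1.5}, and we do not claim that stronger form.

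Several of our tools have precedents. Fractional derivatives of $\chi$ with respect to $\xi$ are central in \cite{LPS}. As a formula for the fractional Laplacian, \eqref{e1.3} goes back to Getoor \cite{Ge} (see also \cite{Dy}). Playing a kinetic density against a complementary one is in the spirit of the hypograph and epigraph arguments of \cite{AMT}. The use of functions of a stream function as multipliers is familiar from planar transport theory (see, e.g., \cite{ABC}).

The decay of periodic entropy solutions of \eqref{e1.1} was proved by Chen and Frid \cite{CF1}. Frid \cite{Fr} extended their method to solutions which are almost periodic at each time, under a growth condition on their inclusion intervals. For scalar equations, decay for general Besicovitch almost periodic data was proved in \cite{Pv2}. Theorem~\ref{T:1.3} removes both hypotheses of \cite{Fr} for \eqref{e1.1}.

\subsection{Plan of the paper}

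Section~\ref{S:2} contains the properties of the entropy kernels. In Section~\ref{S:3} we study recurrent solutions without dissipation in a half-plane. In Section~\ref{S:4} we reduce the general case to the recurrent one and obtain a Liouville theorem. Theorems~\ref{T:1.1} and \ref{T:1.2} are proved in Section~\ref{S:5}, and Theorem~\ref{T:1.3} in Section~\ref{S:6}. The computation behind \eqref{e1.3} is given in Appendix~\ref{S:A}.

\section{The entropy kernels}\label{S:2}

In this section we describe the Hilbert space geometry of the kernels and introduce the complementary pairs. We also recall the compactness theorem that we need.

Let $\cH$ be the space of real elements of $H^\lambda(\R)$ supported in $[-M,M]$. Let $\Lambda$ be the Fourier multiplier with symbol $c|k|^{2\lambda}$, where $c>0$ is fixed in Lemma~\ref{L:2.1}. Since $2\lambda>-1$ and the supports are confined to a fixed interval, the inner product
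$$
(h,h'):=\la\Lambda h,h'\ra
$$
defines on $\cH$ a norm $\|\cdot\|$ equivalent to that of $H^\lambda(\R)$. We will use repeatedly the following fact, which is proved by dilating and mollifying:
\begin{equation}\label{e2.1}
C_c^\infty((z,w))\ \text{ is dense in }\ \{h\in H^\lambda(\R)\,:\,\supp h\subset[z,w]\}.
\end{equation}

Let $\chi_0(s)=c_\lambda(1-s^2)_+^\lambda$. Its Fourier transform is $O(|k|^{-\lambda-1})$, so $\chi_0$ and $s\chi_0$ belong to $H^\lambda(\R)$. The next lemma is proved in Appendix~\ref{S:A}.

\begin{lemma}[{\em cf.} \cite{Ge,Dy}]\label{L:2.1}
The constant $c>0$ can be chosen so that $R_0:=\Lambda\chi_0$ and $R_1:=\Lambda(s\chi_0)$ satisfy
$$
R_0=1,\quad \theta R_1=s\quad\text{on }(-1,1),\qquad\qquad \theta R_1'=\theta sR_0'+R_0\quad\text{in }\DD'(\R).
$$
\end{lemma}

For $n=(n_t,n_x)\in\R^2\setminus\{0\}$ we set
$$
\psi_n(U):=n_t\chi(U)+n_x\psi(U),\qquad \ell_n(\xi):=n_t+n_x\xi .
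$$

\begin{proposition}\label{P:2.1}
If $U\in\cS$ is not the vacuum, then
\begin{equation}\label{e2.2}
(\psi_n(U),h)=\la h,\ell_n\ra\qquad\text{for all $h\in\cH$ supported in }[z,w].
\end{equation}
For every $U\in\cS$,
\begin{equation}\label{e2.3}
\|\psi_n(U)\|^2=\la\psi_n(U),\ell_n\ra .
\end{equation}
The map $\psi_n:\cS\to\cH$ is continuous and injective.
\end{proposition}

\begin{proof}
With $s=(\xi-u)/\rho^\theta$ we have $\chi=\rho^{2\theta\lambda}\chi_0(s)$ and $\psi=(u+\theta\rho^\theta s)\chi$. Hence
\begin{equation}\label{e2.4}
\Lambda\chi=R_0(s),\qquad \Lambda\psi=uR_0(s)+\theta\rho^\theta R_1(s),
\end{equation}
and Lemma~\ref{L:2.1} gives \eqref{e1.3}. Now \eqref{e2.2} follows from \eqref{e2.1}, and \eqref{e2.3} is the case $h=\psi_n(U)$.

Continuity away from the vacuum follows from the continuity of translations and dilations in $H^\lambda$. At the vacuum it follows from \eqref{e2.3}, which gives $\|\psi_n(U)\|^2\le C\rho$. Finally, for $\rho>0$ the function $\psi_n(U)$ is the product of $\chi(U)$ and a nonzero affine function. So its support is exactly $[z,w]$, and this determines $U$.
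\end{proof}

For $\gamma\ne3$ we now define two pairs of kernels, of which the first is always the more regular:
\begin{equation}\label{e2.5}
(e,f;\,e^*,f^*):=
\begin{cases}
(\chi,\ \psi;\ 1-\Lambda\chi,\ \xi-\Lambda\psi), & 1<\gamma<3,\\
(1-\Lambda\chi,\ \xi-\Lambda\psi;\ \chi,\ \psi), & \gamma>3.
\end{cases}
\end{equation}

\begin{proposition}\label{P:2.2}
Let $\gamma\neq3$ and $I=[-M-1,M+1]$. There is a separable Banach algebra $\cA$, containing $C^\infty(I)$ and continuously embedded in $C(I)$, with the following properties.
\begin{enumerate}
\item[(i)] For $\phi\in C^\infty(\R)$, the map $a\mapsto\phi(a)$ is of class $C^1$ from $\cA$ to $\cA$ and is bounded on bounded sets. Its differential is $b\mapsto\phi'(a)b$.
\item[(ii)] For each $a\in\cA$ there is an integer $N\ge1$ such that $a^N$ is a limit in $\cA$ of sums $a_++a_-$, with $a_\pm\in\cA$ and $\supp a_\pm\subset\{\pm a>0\}$.
\item[(iii)] The maps $e,f:\cS\to\cA$ are bounded and Borel, and $e^*,f^*:\cS\to\cA^*$ are continuous. There is $L>0$ such that $|f(U)|\le Le(U)$ on $I$ for all $U\in\cS$.
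\item[(iv)] If $g\in\cA$ vanishes on $\{e(U)=0\}$, then $\la e^*(U),g\ra=\la f^*(U),g\ra=0$.
\end{enumerate}
\end{proposition}

\begin{proof}
{\em Step \#1: the case $1<\gamma<3$.} Here $\lambda>0$. Let $\cA$ be the space of restrictions to $I$ of functions in $H^\lambda(\R)\cap C_0(\R)$, with the quotient norm. The space $H^\lambda\cap L^\infty$ is an algebra, and smooth functions vanishing at $0$ act on it by composition, boundedly on bounded sets \cite[Corollary~2.86 and Theorem~2.87]{BCD}. This and Taylor's formula give (i).

For fixed $a$, the linear map $\phi\mapsto\phi(a)$ from $C^\infty(\R)$ to $\cA$ has closed graph. Hence $\|\phi(a)\|_\cA\le C\|\phi\|_{C^{N-1}([-R,R])}$ for some $N$, $R$ and $C$. Let $\vartheta$ be smooth, equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. Then $y^N(\vartheta(y/\ve)+\vartheta(-y/\ve))\to y^N$ in $C^{N-1}$ as $\ve\to0$. So (ii) holds with $a_\pm=a^N\vartheta(\pm a/\ve)$.

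The maps $\chi,\psi$ are continuous into $\cH$ and into $C_0(\R)$, hence into $\cA$, and $|\psi|\le L\chi$. Fix $\zeta\in C_c^\infty(\operatorname{int}I)$ equal to $1$ on $[-M,M]$. We let $e^*,f^*\in H^{-\lambda}_{\rm loc}(\R)$ act on $g\in\cA$ by pairing them with $\zeta g$. This gives (iii), and (iv) follows from \eqref{e2.2}.

{\em Step \#2: the case $\gamma>3$.} Here $-1/2<\lambda<0$. Let $\cA=C(I)$, for which (i) and (ii) are clear. The maps $e^*=\chi$ and $f^*=\psi$ are continuous into $L^1(I)\subset\cA^*$.

The operator $\Lambda$ is convolution with a positive multiple of $|s|^{-1-2\lambda}$. By H\"older's inequality, with $\chi_0\in L^q$ and $1/(2|\lambda|)<q<1/|\lambda|$, the functions $R_0,R_1$ are continuous. Also, $R_0$ is even, positive, and strictly decreasing on $[1,\infty)$. Put $h_0=1-R_0$ and $h_1=s-\theta R_1$. Both vanish on $[-1,1]$, we have $0<h_0<1$ elsewhere, and $h_1'=h_0+\theta sh_0'$ by Lemma~\ref{L:2.1}. Integrating, we get $|h_1(s)|\le(1+\theta)|s|h_0(s)$. By \eqref{e2.4}, for $\rho>0$,
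$$
e(U)=h_0(s),\qquad f(U)=uh_0(s)+\rho^\theta h_1(s),
$$
so that $|f|\le(|u|+(1+\theta)|\xi-u|)e$. These expressions are continuous from $\{\rho>0\}$ into $C(I)$. At the vacuum, $e=1$ and $f=\xi$. This proves (iii). Since $\{e(U)=0\}=[z,w]$ for $\rho>0$, (iv) holds as well.
\end{proof}

The following reduction theorem is the one deep result that we quote.

\begin{theorem}[\cite{DP,DCL,LPT,LPS}]\label{T:2.1}
Let $\gamma>1$ and let $\nu$ be a probability measure on $\cS$ such that, for all $g,g'\in C(\R)$,
$$
\la\nu,\eta_gq_{g'}-\eta_{g'}q_g\ra=\la\nu,\eta_g\ra\la\nu,q_{g'}\ra-\la\nu,\eta_{g'}\ra\la\nu,q_g\ra .
$$
Then $\nu$ is a Dirac mass in the variables $(\rho,m)$.
\end{theorem}

By density it suffices to check this relation for polynomials. Murat's lemma and the div-curl lemma \cite{Mu,Ta} then yield the following.

\begin{corollary}\label{C:2.1}
Let $U^j$ be $\cS$-valued measurable maps on an open subset of $\R^2$. Suppose that, for each polynomial $g$, the distributions $\po_t\eta_g(U^j)+\po_xq_g(U^j)$ are measures, locally bounded uniformly in $j$. Then $(U^j)$ is relatively compact in $L^1_{\rm loc}$.
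\end{corollary}

\section{Solutions without dissipation in a half-plane}\label{S:3}

In this section we introduce the solutions which arise as blow-up limits, and we prove the main property of those which are recurrent. Let $n,\tau$ be an orthonormal basis of $\R^2$, and let $\Pi=\{X=(t,x)\,:\,X\cdot n>0\}$.

\begin{definition}\label{D:3.1}
For $p\in\cH$, let $\cK(n,p)$ be the set of measurable maps $V:\Pi\to\cS$ such that
\begin{equation}\label{e3.1}
\iint_\Pi\big(\chi(V)\,\omega_t+\psi(V)\,\omega_x\big)\,dx\,dt+p\int_{\po\Pi}\omega=0\quad\text{in }\cH,
\end{equation}
for all compactly supported Lipschitz functions $\omega:\overline\Pi\to\R$.
\end{definition}

The translations $T_sV:=V(\cdot+s\tau)$ preserve $\cK(n,p)$.

For the rest of this section, let $\gamma\ne3$ and $V\in\cK(n,p)$, and write $e,f,e^*,f^*$ for the kernels \eqref{e2.5} evaluated at $V$. The constant field $(1,\xi)$ satisfies the analogue of \eqref{e3.1} with $\ell_n$ in place of $p$. So, applying $\Lambda$ to \eqref{e3.1}, we obtain
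\begin{equation}\label{e3.2}
\begin{aligned}
&\iint_\Pi(e\,\omega_t+f\,\omega_x)\,dx\,dt+r\int_{\po\Pi}\omega=0,\\
&\iint_\Pi(e^*\omega_t+f^*\omega_x)\,dx\,dt+r^*\int_{\po\Pi}\omega=0,
\end{aligned}
\end{equation}
where $(r,r^*)=(p,\ell_n-\Lambda p)$ if $\gamma<3$, and $(r,r^*)=(\ell_n-\Lambda p,p)$ if $\gamma>3$. The double integrals are Bochner integrals in $\cA$ and $\cA^*$, respectively. In particular, $r\in\cA$ and $r^*\in\cA^*$.

We extend the fields to $\R^2\setminus\Pi$ by $(e,f)=rn$ and $(e^*,f^*)=r^*n$. Then \eqref{e3.2} says that both are divergence free in $\R^2$. Hence there is a Lipschitz \emph{stream function} $\Psi=\Psi_V:\R^2\to\cA$ with
$$
\Psi_x=e,\qquad \Psi_t=-f,\qquad \Psi(0)=0 .
$$
It is the locally uniform limit of the stream functions of the mollified fields. This follows from Morrey's inequality, which extends to Banach valued maps by duality. The same inequality shows that $\Psi$ is differentiable at every Lebesgue point of $(e,f)$.

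\begin{definition}\label{D:3.2}
We say that $V$ is \emph{recurrent} if there are $s_j\to\infty$ such that $\Psi_{T_{s_j}V}\to\Psi_V$ in $\cA$, locally uniformly on $\overline\Pi$.
\end{definition}

\begin{proposition}\label{P:3.1}
Let $\gamma\ne3$ and let $V\in\cK(n,p)$ be recurrent. Then, for a.e.\ $X_0\in\Pi$,
$$
\la r^*,g\ra=0\qquad\text{for all $g\in\cA$ with }\supp g\subset\{e(X_0)>0\}.
$$
\end{proposition}

The proof uses only \eqref{e3.2}, Proposition~\ref{P:2.2} and recurrence, and this allows us to normalize $n$. If $n_x\ne0$, we take $X\cdot n$ as the new space variable and replace $f,f^*$ by $n_te+n_xf$, $n_te^*+n_xf^*$. If $n=(-1,0)$, we change the signs of $t$, $f$, $f^*$, $r$ and $r^*$. These operations preserve \eqref{e3.2} and (iii), (iv) of Proposition~\ref{P:2.2}, with another $L$, and they multiply $\Psi|_{\overline\Pi}$ by a nonzero constant. So we may assume that
$$
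n=(1,0)\qquad\text{or}\qquad n=(0,1),
$$
the extension to $\R^2$ being made after this normalization.

Inequalities between elements of $\cA$ are meant pointwise in $\xi$. Since $|f|\le Le$, the function $\Psi$ is nondecreasing in $x$ on $\overline\Pi$, and
\begin{equation}\label{e3.3}
\Psi(t,x+L|t-t'|)\ge\Psi(t',x)
\end{equation}
whenever both points lie in $\overline\Pi$.

\begin{lemma}[Renormalization]\label{L:3.1}
Let $a,b,g\in\cA$ and $\phi\in C^\infty(\R)$, and set $Z=\Psi+bt-a$. Then
\begin{equation}\label{e3.4}
\po_t\la e^*,g\phi(Z)\ra+\po_x\la f^*,g\phi(Z)\ra=\la e^*,bg\phi'(Z)\ra\qquad\text{in }\DD'(\R^2).
\end{equation}
\end{lemma}

\begin{proof}
Mollify $\Psi$, $e^*$ and $f^*$ in $(t,x)$, and apply the chain rule and the Leibniz rule. The mollified $\Psi$ converges uniformly, and the four mollified fields converge boundedly a.e. In the limit we find that the left-hand side of \eqref{e3.4} equals
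$$
\la e^*,bg\phi'(Z)\ra-\la e^*,fg\phi'(Z)\ra+\la f^*,eg\phi'(Z)\ra .
$$
In $\Pi$ each of the last two terms is zero by Proposition~\ref{P:2.2}(iv), because $e$ and $f$ vanish on $\{e=0\}$. Outside $\Pi$ they are zero because either $e=e^*=0$ or $f=f^*=0$ there.
\end{proof}

From now on, $X_0=(t_0,x_0)\in\Pi$ is a Lebesgue point of $e$, $f$ and $e^*$, as almost every point is. We also fix a compact subset $K$ of $\{e(X_0)>0\}$.

\begin{lemma}\label{L:3.2}
Let $b,g\in\cA$ with $\supp g\subset K$, and let $\phi\in C_c^\infty(\R)$. Then
$$
\lim_{\delta\to0}\frac1{\delta^2}\int_{t_0}^{t_0+\delta}\!\!\int_\R
\Big\la e^*,\,g\,\phi\Big(\frac{\Psi-\Psi(X_0)+b(t-t_0)}{\delta}\Big)\Big\ra\,dx\,dt=0 .
$$
\end{lemma}

\begin{proof}
Write $(t,x)=X_0+\delta(s,y)$, with $0\le s\le1$. The argument $Z_\delta$ of $\phi$ is nondecreasing in $y$. It converges in $\cA$, locally uniformly in $(s,y)$, to $ye(X_0)+s(b-f(X_0))$. Since $\min_Ke(X_0)>0$, there is $Y$ such that $g\phi(Z_\delta)=0$ for $|y|\ge Y$ and all small $\delta$.

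For $|y|\le Y$, the element $g\phi(Z_\delta)$ is bounded in $\cA$. It is annihilated by $e^*(X_0)$, by Proposition~\ref{P:2.2}(iv). So the expression in the statement is bounded by
$$
C\int_0^1\!\!\int_{-Y}^Y\|e^*(X_0+\delta(s,y))-e^*(X_0)\|_{\cA^*}\,dy\,ds,
$$
which tends to zero.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:3.1}]
We must show that $\la r^*,g\ra=0$ whenever $\supp g\subset K$.

{\em Step \#1: the case $n=(1,0)$.} Here $\Psi=rx$ for $t\le0$, and \eqref{e3.3} gives
\begin{equation}\label{e3.5}
r(x-Lt)\le\Psi(t,x)\le r(x+Lt),\qquad t\ge0 .
\end{equation}
Thus $r\ge0$. If $r(\xi)=0$, then $\Psi(\cdot)(\xi)\equiv0$, and so $e(X_0)(\xi)=0$. Therefore $r>0$ on $K$.

Take $\phi\in C_c^\infty(\R)$ with $\int\phi=1$, and consider
$$
\frac1\delta\int_\R\Big\la e^*,\,rg\,\phi\Big(\frac{\Psi-\Psi(X_0)}\delta\Big)\Big\ra\,dx .
$$
By \eqref{e3.5}, the second factor in the bracket vanishes for large $|x|$, locally uniformly in $t$. By Lemma~\ref{L:3.1} with $b=0$, the integral has the same value for a.e.\ $t\in\R$. For $t<0$ we have $e^*=r^*$ and $\Psi=rx$, so this value is $\la r^*,g\ra$. Averaging over $t\in(t_0,t_0+\delta)$ and using Lemma~\ref{L:3.2}, we get $\la r^*,g\ra=0$.

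{\em Step \#2: a family of functionals for $n=(0,1)$.} Now $r$ may vanish on $K$, as it does for a constant subsonic flow. Let
$$
A(t,x):=\Psi(t,x)+rt,\qquad a:=A(X_0).
$$
Then $A=0$ for $x\le0$, $A$ is nondecreasing in $x$, and $\|A(t,x)\|_\cA\le C|x|$. Since $A_x(X_0)=e(X_0)>0$ on $K$, there is $\delta_0>0$ such that
\begin{equation}\label{e3.6}
a>\delta_0\quad\text{and}\quad A(t_0,x_0+1)>a+\delta_0\qquad\text{on }K.
\end{equation}
By \eqref{e3.3}, the limit $\Psi_\infty(\xi)=\lim_{x\to\infty}\Psi(t,x)(\xi)$ does not depend on $t$. Moreover, $\Psi_\infty+rt\ge0$ for all $t\in\R$, so $\Psi_\infty=+\infty$ wherever $r\neq0$. Consequently,
\begin{equation}\label{e3.7}
\lim_{x\to\infty}A(t,x)(\xi)\ \text{ is independent of $t$, and equals $+\infty$ if }r(\xi)\ne0.
\end{equation}
By \eqref{e3.6}, \eqref{e3.7}, monotonicity and compactness, for each compact interval of times there is $x_1$ such that $A(t,x)>a+\delta_0$ on $K$ for all $x\ge x_1$.

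Let $g\in\cA$ be supported in $K$, and let $\phi\in C^\infty(\R)$ vanish on $[\delta_0,\infty)$. By the preceding remark,
$$
F_{g,\phi}(t):=\int_0^\infty\la e^*,g\,\phi(A-a)\ra\,dx
$$
defines an element of $L^\infty_{\rm loc}(\R)$, which depends continuously on $g$. Apply Lemma~\ref{L:3.1} with $b=r$ and integrate in $x$. Since $(e^*,f^*)=(0,r^*)$ and $A=0$ for $x<0$, we obtain
\begin{equation}\label{e3.8}
F_{g,\phi}'=F_{rg,\phi'}+\la r^*,g\,\phi(-a)\ra\qquad\text{in }\DD'(\R).
\end{equation}

{\em Step \#3: $F_{g,\phi}$ is constant if $r$ has a strict sign on $\supp g$.} Suppose that $r>0$ on $\supp g$, and let
$$
G(t,t_1):=\int_0^\infty\la e^*(t,x),g\,\phi(\Psi(t,x)+rt_1-a)\ra\,dx .
$$
The argument of $\phi$ equals $A(t,x)+r(t_1-t)-a$. By \eqref{e3.7}, the range of integration is bounded, locally uniformly in $(t,t_1)$. Since $A\ge0$, we have $G=0$ when $t_1-t$ is large. Lemma~\ref{L:3.1}, with $b=0$ and with $a-rt_1$ in place of $a$, gives $\po_tG=\la r^*,g\phi(r(t_1-t)-a)\ra$. Hence, for each $t_1$ and a.e.\ $t$,
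$$
G(t,t_1)=\int_{t_1-t}^\infty\la r^*,g\,\phi(r\sigma-a)\ra\,d\sigma .
$$
For a.e.\ $t$ this holds for all rational $t_1$, and then for all $t_1$, because both sides are continuous in $t_1$. Taking $t_1=t$ shows that $F_{g,\phi}$ is constant. If $r<0$ on $\supp g$, we argue in the same way, using that $G=0$ when $t-t_1$ is large.

{\em Step \#4: $F_{g,\phi}$ is always constant.} By Proposition~\ref{P:2.2}(ii), there is $N$ such that $r^Ng$ is a limit in $\cA$ of sums of two functions covered by Step \#3. So $F_{r^Ng,\phi^{(N)}}$ is constant. Iterating \eqref{e3.8}, we find
$$
F_{g,\phi}^{(N+1)}=F'_{r^Ng,\phi^{(N)}}=0 .
$$
Thus $F_{g,\phi}$ is a polynomial in $t$.

Choose $x_1$ such that $A(t,x_1)>a+\delta_0$ on $K$ for $0\le t\le1$. Note that $A(t,x)=\Psi(t,x)-\Psi(t,0)$. By recurrence, there are $t_j$ with $|t_j|\to\infty$ such that $A(t,x_1)>a+\delta_0$ on $K$ for $t_j\le t\le t_j+1$. On these intervals the integral defining $F_{g,\phi}$ extends only over $(0,x_1)$, where $\|A\|_\cA\le Cx_1$. So $F_{g,\phi}$ is bounded there, uniformly in $j$. A polynomial with this property is constant.

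{\em Step \#5: conclusion.} Let $\phi_0$ be smooth, equal to $1$ on $(-\infty,-1]$ and to $0$ on $[1,\infty)$. Take $\phi=\phi_0(\cdot/\delta)$ with $0<\delta<\delta_0$. By \eqref{e3.6}, $g\phi(-a)=g$. So \eqref{e3.8} and Step \#4 give, for a.e.\ $t$,
$$
\la r^*,g\ra=-\frac1\delta\int_0^\infty\Big\la e^*,\,rg\,\phi_0'\Big(\frac{A-a}{\delta}\Big)\Big\ra\,dx .
$$
Average over $t\in(t_0,t_0+\delta)$ and apply Lemma~\ref{L:3.2} with $b=r$. It follows that $\la r^*,g\ra=0$.
\end{proof}

\section{Reduction to the recurrent case}\label{S:4}

In this section we endow $\cK(n,p)$ with an invariant measure and use the corresponding mean value to prove the following result. From here on $\gamma>1$ is arbitrary.

\begin{theorem}[Liouville theorem]\label{T:4.1}
If $\cK(n,p)$ is not empty, then $p=\psi_n(\bar U)$ for a unique $\bar U\in\cS$, and the constant $\bar U$ is the only element of $\cK(n,p)$.
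\end{theorem}

Assume that $\cK=\cK(n,p)$ is not empty, and give it the topology of $L^1_{\rm loc}(\overline\Pi)$. It is closed, because $\chi$ and $\psi$ are continuous on $\cS$. By Corollary~\ref{C:2.1} it is therefore a compact metrizable space. The translations $T_s$ form a continuous flow on it. By the Krylov--Bogolyubov theorem, this flow has an invariant Borel probability measure $\mathfrak m$.

We use the coordinates $X=s\tau+yn$, in which \eqref{e3.1} reads
\begin{equation}\label{e4.1}
\int_0^\infty\!\!\int_\R\big(\psi_\tau(V)\,\omega_s+\psi_n(V)\,\omega_y\big)\,ds\,dy+p\int_\R\omega(s,0)\,ds=0 .
\end{equation}
Fix $0\le\alpha\in C_c^\infty(\R)$ with $\int\alpha=1$ and $\alpha(0)>0$. For a continuous function $\Phi$ on $\cS$, with values in $\R$ or in $\cH$, we define the mean value
$$
\Me(\Phi):=\int_\cK\int_0^1\!\!\int_\R\alpha(s)\,\Phi(V(s,y))\,ds\,dy\,d\mathfrak m(V).
$$

\begin{lemma}\label{L:4.1}
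We have $\Me(\psi_n)=p$. If $\gamma\neq3$, then $\mathfrak m$-a.e.\ $V\in\cK$ is recurrent.
\end{lemma}

\begin{proof}
Take $\omega=\alpha(s)(1-y)_+$ in \eqref{e4.1} and integrate with respect to $\mathfrak m$. This gives
$$
\Me(\psi_n)-p=\frac{d}{d\sigma}\Big|_{\sigma=0}\int_\cK\int_0^1\!\!\int_\R\alpha(s+\sigma)(1-y)\,\psi_\tau(V)\,ds\,dy\,d\mathfrak m(V).
$$
By the invariance of $\mathfrak m$, the integral on the right does not depend on $\sigma$. This proves the first assertion.

For the second one, consider the map $V\mapsto\Psi_V$ from $\cK$ to the Polish space $C(\overline\Pi;\cA)$. For $g\in C_c^\infty(\operatorname{int}I)$, the functions $\int e(U)g\,d\xi$ and $\int f(U)g\,d\xi$ are continuous on $\cS$. Hence $V\mapsto\int\Psi_V(X)g\,d\xi$ is continuous on $\cK$ for each $X$. Countably many of the functionals $\Psi\mapsto\int\Psi(X)g\,d\xi$ separate the points of $C(\overline\Pi;\cA)$, so they generate its Borel $\sigma$-algebra. Thus $V\mapsto\Psi_V$ is Borel. It remains to apply Poincar\'e's recurrence theorem, for $T_1$, to the preimages of the sets in a countable base of $C(\overline\Pi;\cA)$.
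\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:4.1}]
{\em Step \#1: identification of $p$.} Suppose first that $\gamma\ne3$. By Lemma~\ref{L:4.1}, the conclusion of Proposition~\ref{P:3.1} holds for $\mathfrak m$-a.e.\ $V$ and a.e.\ $X_0$. Let $U=V(X_0)$.

If $\gamma<3$, that conclusion says that $\Lambda p=\ell_n$ on $(z,w)$. By \eqref{e2.1},
$$
(\psi_n(U),p)=\la\psi_n(U),\ell_n\ra ,
$$
and this is trivially true also when $U$ is the vacuum. If $\gamma>3$, the conclusion says that $p$ is supported in $[z,w]$, or that $p=0$ when $U$ is the vacuum. By \eqref{e2.2},
$$
(\psi_n(U),p)=\la p,\ell_n\ra .
$$
In both cases, taking mean values and using $\Me(\psi_n)=p$, we obtain
$$
\|p\|^2=\la p,\ell_n\ra .
$$
Now \eqref{e2.3} yields
$$
\Me\big(\|\psi_n-p\|^2\big)=\Me\big(\la\psi_n,\ell_n\ra\big)-\|p\|^2=\la p,\ell_n\ra-\|p\|^2=0 .
$$
Hence $p=\psi_n(\bar U)$ for some $\bar U\in\cS$.

If $\gamma=3$, then $\cH=L^2(-M,M)$ and $\psi=\xi\chi$. For a.e.\ $\xi$ we have $\ell_n(\xi)\ne0$, and \eqref{e3.1} says that $\chi(V)(\xi)$ is constant along the lines of direction $(1,\xi)$, with boundary value $p(\xi)/\ell_n(\xi)$. So $\psi_n(V)=p$ a.e., and we reach the same conclusion. In all cases $\bar U$ is unique, since $\psi_n$ is injective.

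{\em Step \#2: every $V\in\cK$ equals $\bar U$.} Consider the continuous linear functional $\cL(h):=\la h,\ell_n\ra-2(h,p)$ on $\cH$, and set
$$
D(U):=\cL\big(\psi_n(U)-\psi_n(\bar U)\big),\qquad Q(U):=\cL\big(\psi_\tau(U)-\psi_\tau(\bar U)\big).
$$
By \eqref{e2.3}, $D(U)=\|\psi_n(U)-\psi_n(\bar U)\|^2$. So $D$ is continuous and is positive except at $\bar U$, where $Q$ vanishes. Hence, for each $\ve>0$, there is $C_\ve$ such that
\begin{equation}\label{e4.2}
|Q|\le\ve+C_\ve D\qquad\text{on }\cS.
\end{equation}
Both $V$ and the constant $\bar U$ satisfy \eqref{e4.1}. Subtract the two identities, with $\omega=\alpha(s/R)(Y-y)_+$, and apply $\cL$. We get
$$
\int_0^Y\!\!\int_\R\alpha(s/R)\,D(V)\,ds\,dy=\frac1R\int_0^Y\!\!\int_\R\alpha'(s/R)(Y-y)\,Q(V)\,ds\,dy .
$$
The right-hand side is bounded as $R\to\infty$. By Fatou's lemma, $D(V)$ is integrable on the strip $0<y<Y$. Then \eqref{e4.2} shows that the right-hand side tends to zero. Therefore $D(V)=0$ a.e.\ in the strip, and $Y>0$ is arbitrary.
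\end{proof}

\section{Existence of strong traces}\label{S:5}

In this section we combine Theorem~\ref{T:4.1} with the blow-up method of \cite{Va1,Va2}.

\begin{proof}[Proof of Theorem~\ref{T:1.1}]
An entropy solution has finite entropy production in $\Omega$. Indeed, for convex $g$ we may test \eqref{e1.2} with cut-off functions which increase to $1$ in $\Omega$ and whose gradients are bounded in $L^1$. Any polynomial is a difference of two convex $C^2$ functions. So we only assume finite entropy production.

{\em Step \#1: the weak trace.} Let $N(s)=v-\beta'(s)v^\perp$ and $U_y(s)=U(\Sigma(s)+yv)$. The change of variables $(s,y)\mapsto\Sigma(s)+yv$ preserves area, and in these variables
$$
\po_s\la\psi_{v^\perp}(U_y),g\ra+\po_y\la\psi_{N}(U_y),g\ra=\mu_g .
$$
Hence, for a polynomial $g$ and $\alpha\in C_c^1((s_1,s_2))$, the function
$$
y\mapsto\int_{s_1}^{s_2}\alpha(s)\,\la\psi_{N(s)}(U_y(s)),g\ra\,ds
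$$
agrees a.e.\ with a function of bounded variation on $(0,y_0)$. Countably many products $\alpha\otimes g$ span a dense subspace of the dual of $L^2(s_1,s_2;\cH)$. Also, $\psi_N(U_y)$ is bounded in $L^\infty(s_1,s_2;\cH)$. So there is $P\in L^\infty(s_1,s_2;\cH)$ such that
\begin{equation}\label{e5.1}
\psi_N(U_y)\wto P\quad\text{in }L^2(s_1,s_2;\cH),
\end{equation}
as $y\to0$ outside a null set.

Let $\omega$ be a test function vanishing near the three sides of $\Omega$ other than $\Sigma$. Testing with $\omega\min(y/\ve,1)$ and letting $\ve\to0$, we get
\begin{equation}\label{e5.2}
\iint_\Omega\big(\eta_g(U)\omega_t+q_g(U)\omega_x\big)\,dx\,dt+\int_{s_1}^{s_2}\la P(s),g\ra\,\omega(\Sigma(s))\,ds=-\int_\Omega\omega\,d\mu_g .
\end{equation}

{\em Step \#2: blow-up.} Each $|\mu_g|$ is a finite measure on $\Omega$, and so it gives no mass to the curve $\Sigma$. By \cite[Theorem~2.56]{AFP}, almost every $s_0$ satisfies
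\begin{equation}\label{e5.3}
|\mu_g|\big(\Omega\cap B_\ve(\Sigma(s_0))\big)=o(\ve)
\end{equation}
for all monomials $g$, and hence for all polynomials. Fix such an $s_0$ which is also a Lebesgue point of $P$ and of $\beta'$. Put
$$
n=\frac{N(s_0)}{|N(s_0)|},\qquad p=\frac{P(s_0)}{|N(s_0)|},\qquad U^\ve(X)=U(\Sigma(s_0)+\ve X).
$$
The rescaled curves converge locally uniformly to $\po\Pi$, where $\Pi=\{X\cdot n>0\}$. By \eqref{e5.3}, the entropy production of $U^\ve$ tends to zero on bounded sets.

By Corollary~\ref{C:2.1}, any sequence $\ve\to0$ has a subsequence along which $U^\ve\to V$ a.e.\ in $\Pi$. Replace $\omega$ by $\ve^{-1}\omega((\cdot-\Sigma(s_0))/\ve)$ in \eqref{e5.2} and pass to the limit, noting that $|\Sigma'(s_0)|=|N(s_0)|$. We obtain \eqref{e3.1} paired with any polynomial. Polynomials separate the points of $\cH$, so $V\in\cK(n,p)$.

By Theorem~\ref{T:4.1}, $V$ is the constant state $U^\Sigma(s_0)$ determined by
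\begin{equation}\label{e5.4}
P(s_0)=\psi_{N(s_0)}\big(U^\Sigma(s_0)\big).
\end{equation}
This state does not depend on the subsequence, which proves \eqref{e1.6}. The measurability of $U^\Sigma$ follows from \eqref{e1.6}.

{\em Step \#3: strong convergence.} By \eqref{e2.3}, \eqref{e5.1} and \eqref{e5.4},
$$
\int_{s_1}^{s_2}\|\psi_N(U_y)\|^2\,ds=\int_{s_1}^{s_2}\la\psi_N(U_y),\ell_N\ra\,ds
\longrightarrow\int_{s_1}^{s_2}\la P,\ell_N\ra\,ds=\int_{s_1}^{s_2}\|P\|^2\,ds .
$$
So the convergence in \eqref{e5.1} is strong. Any admissible sequence $y\to0$ thus has a subsequence along which $\psi_{N(s)}(U_y(s))\to\psi_{N(s)}(U^\Sigma(s))$ for a.e.\ $s$. Each $\psi_{N(s)}$ is a homeomorphism of $\cS$ onto its image, so $U_y\to U^\Sigma$ a.e.\ along this subsequence. Now \eqref{e1.5} follows by dominated convergence.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:1.2}]
By \eqref{e1.1}, $U$ has a representative which is continuous from $[0,\infty)$ to $L^\infty(\R)$ with the weak-$*$ topology. It takes values in $\cS$, which is closed and convex.

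Fix $t_0\ge0$ and $R>0$. Apply Theorem~\ref{T:1.1} to a rectangle lying above $\{t_0\}\times(-R,R)$ and, if $t_0>0$, to one lying below it. By weak continuity, the traces equal $U(t_0)$. Hence, given $\ve>0$, we have $\|U(t)-U(t_0)\|_{L^1(-R,R)}\le\ve$ for a.e.\ $t$ near $t_0$. By the weak lower semicontinuity of the norm, this holds for all $t$ near $t_0$.
\end{proof}

\section{Asymptotic behavior}\label{S:6}

In this section we prove Theorem~\ref{T:1.3}. As in \cite{CF1,Fr}, we use the scale invariance of \eqref{e1.1}. The rescaled data converge only weakly, and Theorem~\ref{T:1.2} is what allows us to identify the limit. All solutions below are the continuous representatives.

\begin{proposition}\label{P:6.1}
Let $\bar U\in\cS$ and $R,\ve>0$. There is $C>0$ such that every entropy solution $U:(0,\infty)\times\R\to\cS$, with $U_0=U(0,\cdot)$, satisfies
\begin{equation}\label{e6.1}
\frac1t\int_{|x-y|\le Rt}|U(t,x)-\bar U|\,dx\le\ve+C\int_\R e^{-|s|}\,\Big|\frac1t\int_y^{y+ts}(U_0-\bar U)\,dx\Big|\,ds
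\end{equation}
for all $t>0$ and $y\in\R$.
\end{proposition}

\begin{proof}
By scaling and translation we may take $t=1$ and $y=0$. The left-hand side is bounded. So, if the assertion fails, there are entropy solutions $U^j$ such that
\begin{equation}\label{e6.2}
U^j(0)\wto\bar U\ \text{ weakly-$*$},\qquad \int_{-R}^R|U^j(1,x)-\bar U|\,dx>\ve .
\end{equation}
Their entropy productions are locally bounded, uniformly in $j$. By Corollary~\ref{C:2.1}, a subsequence converges a.e.\ to an entropy solution $V$. Passing to the limit in the weak formulation of \eqref{e1.1} with initial data, we see that $V(0)=\bar U$. By Theorem~\ref{T:1.2}, this value is attained strongly.

Write $\bar U=(\bar\rho,\bar\rho\bar u)$, with $\bar u=0$ if $\bar\rho=0$. The convex function $g(\xi)=(\xi-\bar u)^2-\theta\bar\rho^{\gamma-1}$ generates the entropy
$$
\eta_g(U)=\rho(u-\bar u)^2+\frac\theta\gamma\rho^\gamma-\theta\bar\rho^{\gamma-1}\rho ,
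$$
whose only minimum point is $\bar U$. So $D=\eta_g-\eta_g(\bar U)$ and $Q=q_g-q_g(\bar U)$ satisfy the inequalities \eqref{e4.2}. By continuity in time, every entropy solution $W$ satisfies
\begin{equation}\label{e6.3}
\int_\R D(W(t))\,\alpha\,dx\le\int_\R D(W(t'))\,\alpha\,dx+\int_{t'}^t\!\!\int_\R|Q(W)|\,|\alpha'|\,dx\,d\sigma
\end{equation}
for $0\le t'\le t$ and $0\le\alpha\in C_c^\infty(\R)$.

Apply this to $V$, with $t'=0$ and with $\alpha(\cdot/Y)$ in place of $\alpha$, where $\alpha(0)>0$. Letting $Y\to\infty$, we first get $\int_\R D(V(t))\,dx\le Ct$. Then \eqref{e4.2} shows that the flux term tends to zero, and so $V\equiv\bar U$.

Finally, apply \eqref{e6.3} to $U^j$ with $t=1$, and average over $t'\in(1/2,1)$. It follows that $\int D(U^j(1))\alpha\,dx\to0$ for every $\alpha$. This contradicts \eqref{e6.2}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:1.3}]
The mean value $\bar U$ belongs to $\cS$ by convexity. Take $y=0$ in \eqref{e6.1}. As $t\to\infty$, the last term tends to zero by dominated convergence. This proves \eqref{e1.7}.

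Now let $U_0\in\B^1(\R)$. Fix $\ve>0$, and let $C$ be the constant in \eqref{e6.1} for $R=1/2$. Given $\delta>0$, write $U_0-\bar U=W_1+W_2$, where $W_1$ is a trigonometric polynomial without constant term and $N_1(W_2)\le\delta$. Note that $W_1$ has a bounded primitive and that $W_2$ is bounded. Average \eqref{e6.1} over $y\in(-Y,Y)$ and let $Y\to\infty$. We obtain
$$
N_1(U(t,\cdot)-\bar U)\le\ve+\frac{C'}{t}+C\delta\int_\R|s|\,e^{-|s|}\,ds,
$$
where $C'$ depends only on $C$ and $W_1$. Letting $t\to\infty$, then $\delta\to0$, and then $\ve\to0$, we arrive at \eqref{e1.8}.
\end{proof}

\appendix

\section{The fractional derivative of the kernel}\label{S:A}

We include a short proof of Lemma~\ref{L:2.1} which covers all $\lambda>-1/2$ at once. For a tempered distribution $h$ and $\sigma\in\R$, the Fourier transform gives the equivalence
\begin{equation}\label{eA.1}
(1-s^2)h'+2\sigma sh=0\quad\Longleftrightarrow\quad k\hat h''+(2\sigma+2)\hat h'+k\hat h=0 .
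\end{equation}
The function $\chi_0$ satisfies the equation on the left with $\sigma=\lambda$. So the smooth function $y=\hat\chi_0$ satisfies the one on the right.

Let $G(k)=k|k|^{2\lambda}y(k)$. For $k\ne0$, a direct computation gives
$$
kG''-2\lambda G'+kG=k|k|^{2\lambda}\big(ky''+(2\lambda+2)y'+ky\big)=0 .
$$
Since $2\lambda+1>0$, both $G$ and $kG'$ are locally absolutely continuous on $\R$. So this equation holds in $\DD'(\R)$. Now $G$ is a constant multiple of the Fourier transform of $R_0'$. Hence $R_0'$ satisfies \eqref{eA.1} with $\sigma=-\lambda-1$, and on $(-1,1)$ it is a multiple of the even function $(1-s^2)^{-\lambda-1}$. But $R_0'$ is odd. Therefore $R_0$ is equal to a constant $c'$ on $(-1,1)$.

By \eqref{e2.1}, $c'\int\chi_0\,ds=\la\Lambda\chi_0,\chi_0\ra>0$. So we can choose $c>0$ such that $c'=1$.

The Fourier transforms of $R_1'$, $sR_0'$ and $R_0$ are, respectively,
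$$
-ck|k|^{2\lambda}y',\qquad -cG'=-ck|k|^{2\lambda}y'-c(2\lambda+1)|k|^{2\lambda}y,\qquad c|k|^{2\lambda}y .
$$
Thus $R_1'=sR_0'+(2\lambda+1)R_0$, which is the last identity of the lemma because $\theta(2\lambda+1)=1$. On $(-1,1)$ it gives $\theta R_1'=1$. Since $R_1$ is odd, $\theta R_1=s$ there. \qed

\end{document}
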